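\documentclass[11pt,oneside]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Cor}[equation]{Corollary}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{Ex}[equation]{Example}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\Qb}{\overline{\mathbb Q}}\newcommand{\Zb}{\overline{\mathbb Z}}
\newcommand{\bG}{\mathbf G}\newcommand{\bH}{\mathbf H}
\newcommand{\bM}{\mathbf M}\newcommand{\bT}{\mathbf T}
\newcommand{\hh}{\mathfrak h}\newcommand{\e}{\epsilon}
\newcommand{\cX}{\mathcal X}\newcommand{\cY}{\mathcal Y}
\newcommand{\disc}{\operatorname{disc}}\newcommand{\End}{\operatorname{End}}
\newcommand{\dR}{\mathrm{dR}}

\begin{document}

\title{Heights of special subvarieties and of their compact duals}
\author{Claude}
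\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Z$ be a special subvariety of a Siegel modular variety whose Hodge group is semisimple, has no compact real factor, and acts through standard or spin representations. We show that, as $Z$ varies, its normalized height is asymptotic to the height of its compact dual, and hence has the order of the logarithm of its discriminant. No condition is imposed at any prime, and $Z$ need not be compact. This extends Cohen's asymptotic formula for modular polynomials to Hilbert--Siegel varieties and to Noether--Lefschetz loci of every positive dimension, and yields a Northcott property for these subvarieties.
\end{abstract}

\maketitle

\section{Introduction}

The special subvarieties of a torus or of an abelian variety are its subvarieties of canonical height zero. Special subvarieties of a Shimura variety behave differently, and it is a basic problem to find how their heights grow. The model result is Cohen's theorem \cite{Co}: the logarithm of the largest coefficient of the modular polynomial $\Phi_n(x,y)$ is asymptotic to $6\deg_x(\Phi_n)\log n$. In this paper we obtain an asymptotic formula for special subvarieties whose Hodge group is semisimple without compact factors, apart from three exceptional series.

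Heights have been computed exactly for several families: Hecke correspondences on the modular curve \cite{Au}, Shimura curves (\cite{KRY}, \cite{Yu}), Hilbert modular surfaces of prime discriminant \cite{BBK}, and certain unitary Shimura varieties (\cite{BH}, \cite{Gu}). For orthogonal Shimura varieties H\"ormann \cite{Ho} obtained a formula up to the contributions of very bad primes. Kieffer \cite{Kie} proved upper bounds for modular equations, and the question of height bounds for arbitrary special subvarieties is raised in \cite{LL}. The bad primes cannot be left out of an asymptotic formula, since they produce the main term.

\subsection{Heights of strongly special subvarieties}

Let $V_\Z=\Z^{2g}$ carry the standard symplectic form $\psi$, and set $V=V_\Z\otimes\Q$ and $\bG=\operatorname{Sp}(V)$. A point $x$ of the Siegel space $\mathfrak S_g$ is a Hodge structure of weight one on $V$ polarized by $\psi$. We write $m_x$ for its Hodge metric on $V_\C$. Let $\Gamma$ be the principal congruence subgroup of level $12$, and regard $S=\Gamma\backslash\mathfrak S_g$ as a variety over $\Qb\subset\C$. The level is only a convenience.

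Fix a model and a metric for the Hodge line bundle $\omega$ on the minimal compactification of $S$. The normalized height of a $d$-dimensional subvariety $Z\subset S$ with closure $Z^*$ is
$$h(Z)=\frac{\bar\omega^{d+1}\cdot Z^*}{(d+1)\,\omega^d\cdot Z^*}.$$
Other choices change it by a bounded amount. Up to a constant factor and a bounded term, it is the height of the Chow form of $Z^*$ divided by the degree.

Let $\bH\subset\bG$ be the Hodge group of a point $x$, with Lie algebra $\hh$. The image $Z$ of $\bH(\R)^+x$ in $S$ is a special subvariety. We say that $Z$ is \emph{of standard type} if:
\begin{enumerate}
\item[(i)] $\bH$ is semisimple, so that $Z$ is strongly special in the sense of \cite{CU};
\item[(ii)] every simple factor of $\hh_\R$ is $\mathfrak{sp}_{2n}(\R)$, $\mathfrak{su}(n,n)$ or $\mathfrak{so}(n,2)$;
\item[(iii)] $V_\C$ contains the standard representation of each factor of the first two kinds, and the spin representation, or both half-spin representations, of each factor of the third kind.
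\end{enumerate}
Examples are the Hilbert--Siegel varieties attached to arbitrary orders, their totally indefinite quaternionic analogues, the Weil loci of imaginary quadratic fields, the Kuga--Satake images of Noether--Lefschetz loci, and Hecke correspondences between any of these.

The \emph{discriminant} $\disc(Z)$ is the absolute value of the discriminant of the trace form on $\hh\cap\End(V_\Z)$ (cf.\ \cite{EMV}). The \emph{compact dual} $\check Z$ is the $\bH(\C)$-orbit of $V_x^{0,1}$ in the Lagrangian Grassmannian. Let $\check E$ be the tautological quotient bundle on this Grassmannian. The lattice $V_\Z$ and the metric $m_x$ metrize $\det\check E$, and we define $h(\check Z)$ by the formula above with $\det\check E$ in place of $\omega$. Since $\bH$ fixes the Chow form of $\check Z$, this number does not change when $x$ moves in its $\bH(\R)^+$-orbit.

\begin{Thm}\label{main}
For every $\e>0$ there is $C_\e>0$ such that every special subvariety $Z\subset S$ of standard type satisfies
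$$|h(Z)-h(\check Z)|\le\e\log\disc(Z)+C_\e .$$
For any sequence $Z_i$ of distinct such subvarieties, $\disc(Z_i)\to\infty$ and
$$h(Z_i)\sim h(\check Z_i)\asymp\log\disc(Z_i).$$
\end{Thm}

In particular only finitely many of them have bounded height. In terms of the stable Faltings height $h_F$ of points, we get:

\begin{Cor}\label{north}
There are $c_1,c_2>0$, depending only on $g$, such that the following holds for all but finitely many $Z$ of standard type. The points of $Z(\Qb)$ with $h_F\le c_1\log\disc(Z)$ are not Zariski dense in $Z$, and those with $h_F\le c_2\log\disc(Z)$ are Zariski dense.
\end{Cor}

For Noether--Lefschetz loci the main term is explicit. Fix an integral lattice $L$ of signature $(n,2)$ and an associated orthogonal Shimura variety, for instance a moduli space of polarized K3 surfaces. Let $h_L$ be the normalized height for the line bundle of modular forms of weight one. A primitive sublattice $W\subset L$ of signature $(d,2)$, $d\ge1$, defines a $d$-dimensional special subvariety $Z_W$. Let $c(W)$ be the greatest common divisor of the entries of a Gram matrix of $W$.

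\begin{Cor}\label{NL}
As $|\det W|/c(W)\to\infty$,
$$h_L(Z_W)\sim\frac1{2d+2}\,\log\frac{|\det W|}{c(W)} .$$
\end{Cor}

\begin{Ex}
For $Y_0(n)\subset Y(1)^2$ we find $\frac14\log n$, which is the main term of Cohen's theorem in this normalization. For the Humbert surface of any discriminant $\Delta$ we find $\frac16\log\Delta$, in agreement with \cite{BBK} when $\Delta$ is prime.
\end{Ex}

We do not settle the problem for all special subvarieties. Hodge groups with a central torus or a compact real factor are not treated. By Satake's classification \cite{Sa}, the other excluded cases are those with a factor $\mathfrak{so}^*(2n)$, a factor $\mathfrak{su}(2n-1,1)$ with $n\ge2$, or a factor $\mathfrak{so}(2n,2)$ acting through only one half-spin representation.

\subsection{On the proofs}

The theorem is an asymptotic form of arithmetic Hirzebruch proportionality, a principle put forward by K\"ohler \cite{Ko} and by Maillot and R\"ossler \cite{MR}. We pass to a flag bundle $X$ over $Z$, modelled on the full flag variety $Y$ of $\bH$, and study the difference $\delta$ of the normalized arithmetic intersection numbers on $X$ and on $Y$.

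The first step is local. Each place contributes nearly the same amount on both sides, so that $\delta$ is close to a polynomial on the weight space of $\bH$. At the bad primes we use the Hodge--Tate period map together with Zariski's lemma, and we need no information on the reduction of $Z$. Hodge--Tate norms were used for heights of special points by Pila, Shankar and Tsimerman \cite{PST}; see also \cite{GZ}.

The second step is global. The polynomial is nearly harmonic, because the Gauss--Manin bundle has trivial Chern character. It nearly vanishes on the walls of the Weyl chamber, by Zhang's inequalities. As $\bH$ is semisimple, these two properties force it to be small. Finally, the non-divergence of semisimple orbits relates $h(\check Z)$ to the discriminant.

\medskip
\noindent{\bf Organization:} Section \ref{s:disc} treats discriminants and compact duals. In section \ref{s:flag} we construct $X$ and $Y$ and state the local comparison, Theorem \ref{local}. The results of the introduction are deduced from it in section \ref{s:prop}. Theorem \ref{local} is proved in sections \ref{s:good} and \ref{s:HT}.

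\section{Discriminants and compact duals}\label{s:disc}

Throughout, $Z$ is of standard type and
$$\ell:=2+\log\disc(Z).$$
Implied constants depend on $g$ and on fixed auxiliary choices, never on $Z$ or on a prime.

\begin{Lem}\label{nondiv}
There are finitely many pairs $(\bH_0,x_0)$, coming from subvarieties of standard type, and a compact set $\Omega\subset\bG(\R)$ with the following property. Every $Z$ is the image of $\bH(\R)^+x$, where $(\bH_\R,x)$ is the conjugate of one of these pairs by an element of $\Omega$.
\end{Lem}

\begin{proof}
There are finitely many conjugacy classes of connected semisimple subgroups of $\bG_\R$, and each such subgroup has finitely many conjugacy classes of circles acting on $V$ with weights $\pm1$. So $(\bH_\R,x)$ is the conjugate by some $\gamma\in\bG(\R)$ of a pair from a finite list.

The centralizer of $\bH$ fixes $x$, so it is anisotropic. By the non-divergence theorem of Dani and Margulis \cite{DM}, in the form \cite[Theorem 4.6(1)]{GO} (see also \cite{CU}), the invariant probability measures on the orbits $\Gamma\backslash\Gamma\bH(\R)^+\gamma$ form a relatively compact family, when $\gamma$ is arbitrary and $\bH$ ranges over the semisimple $\Q$-subgroups with anisotropic centralizer and no compact real factor. Hence $\Gamma\bH(\R)^+\gamma$ meets a fixed compact set $\Omega$. It remains to move $x$ in its orbit and conjugate by an element of $\Gamma$.
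\end{proof}

From now on we fix $(\bH_0,x_0)$ and represent $Z$ in this way. Then $m:=m_x$ stays in a compact set of metrics. The Cartan involution of $m$ preserves $\hh_\R$, so the covolume of $\hh\cap\End(V_\Z)$ for $m$ is $\disc(Z)^{1/2}$. Hence the Weil height of $\hh$, as a point of a Grassmannian, is
\begin{equation}\label{hth}
\operatorname{ht}(\hh)=\tfrac12\ell+O(1).
\end{equation}
Each $\hh$ gives finitely many $Z$. So only finitely many $Z$ have bounded discriminant.

\begin{Lem}\label{reductive}
There is an integer $c_0$, divisible by $6$, such that for $p\nmid c_0\disc(Z)$ the closures of $\bH$ and of $\mathbb G_m\bH$ in $\operatorname{GL}(V_{\Z_p})$ are reductive group schemes.
\end{Lem}

\begin{proof}
Let $U$ be the open subscheme of the Grassmannian of $\End(V_\Z)$ where the trace form is nondegenerate. On the variety of subalgebras in $U_\Q$, the ratio of the determinants of the Killing form and the trace form is an invariant regular function. So the closure in $U_\Q$ of the $\bG$-orbit of $\hh_0$ consists of semisimple subalgebras. These are rigid, and hence the orbit is closed.

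Thus for a suitable $c_0$ the orbit map $\bG\to U$ is, over $\Z[1/c_0]$, a smooth surjection onto a closed subscheme. If $p\nmid c_0\disc(Z)$, then $\hh$ is a $\Z_p$-point of this subscheme, so $\bH$ is conjugate to $\bH_0$ under $\bG(\Zb_p)$. The claim holds for $\bH_0$ after enlarging $c_0$.
\end{proof}

Let $\mu_0$ be a cocharacter of $\bH_0$ over $\Qb$ which is $\bH_0(\C)$-conjugate to the one acting with weight $1$ on $V^{1,0}_{x_0}$ and $-1$ on $V^{0,1}_{x_0}$.

\begin{Prop}\label{dual}
There is $\gamma\in\bG(\Qb)$ of height $O(\ell)$ such that $\bH=\gamma\bH_0\gamma^{-1}$ and $\mu:=\gamma\mu_0\gamma^{-1}$ lies in the $\bH(\C)$-conjugacy class defined by $x$. Moreover $h(\check Z)\asymp\ell$ when $\ell$ is large.
\end{Prop}

\begin{proof}
Under a quasi-finite morphism of fixed quasi-projective varieties, the height of a point and that of its image are bounded linearly in terms of each other.

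Let $\mathbf N$ be the stabilizer of $\bH_0$ and of the class of $\mu_0$. It has finite index in the normalizer of $\bH_0$. Choose finitely many locally closed subvarieties of $\bG$ which map quasi-finitely to $\bG/\mathbf N$ and whose images cover it. Taking $\gamma$ in one of them, we get the first claim from \eqref{hth}.

Since $m$ is bounded, $h(\check Z)$ is, up to $O(1)$, a fixed positive multiple of the height of the Chow point of $\check Z=\gamma\check Z_0$. So $h(\check Z)\ll\ell$.

For the lower bound, let $\mathbf S\supset\bH_0$ be the connected stabilizer of $\check Z_0$ in $\bG$. As $\bH_0(\R)$ has no compact factor, the connected automorphism group of the Hermitian symmetric space $\check Z_0$ is the adjoint group of $\bH_0$. Hence $\operatorname{Lie}\mathbf S=\hh_0\oplus\mathfrak s$, where $\mathfrak s$ is the ideal acting trivially on $\check Z_0$. This ideal preserves the $(-1)$-weight space of $\mu_0$, so the weights of $\mu_0$ on $\mathfrak s$ are $\le0$. Their sum is zero because $\bH_0$ is semisimple. Thus $\mu_0$ centralizes $\mathfrak s$, and so does $\bH_0$, which is generated by the conjugates of $\mu_0$.

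Therefore $\mathbf S$ normalizes $\hh_0$. The variety $\bG/\mathbf S$ maps quasi-finitely to the Chow variety, and it maps to the Grassmannian by $\gamma\mapsto\gamma\hh_0\gamma^{-1}$. So $\operatorname{ht}(\hh)$ is bounded linearly in terms of $h(\check Z)$.
\end{proof}

\section{Flag bundles}\label{s:flag}

\subsection{Arithmetic intersection numbers}\label{ss:int}

A metrized line bundle on a projective variety over a number field $k$ is a line bundle with an extension to a projective model and smooth hermitian metrics at the archimedean places. Intersection numbers \cite{BGS} are divided by $[k:\Q]$. Absolute values extend the usual ones on $\Q$, and $n_v=[k_v:\Q_v]/[k:\Q]$. If $\dim X=N$ and $t$ is a nowhere vanishing section of $F_0$ on $X$, then
\begin{equation}\label{sumv}
\bar F_0\cdots\bar F_N\cdot X=\sum_v n_v\int_{X_v}-\log\|t\|_v\;c_1(\bar F_1)\cdots c_1(\bar F_N).
\end{equation}
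At a finite place the measure is that of \cite{CL}. On a normal model carrying the $F_i$, with algebraically closed residue field and special fibre $\sum m_GG$,
\begin{equation}\label{CLm}
\int\varphi\;c_1(\bar F_1)\cdots c_1(\bar F_N)=\sum_G m_G\,\varphi(G)\,(F_1\cdots F_N\cdot G),
\end{equation}
where $\varphi(G)$ is the value of $\varphi$ at points reducing to a general point of $G$.

Let $P$ be a fixed projective variety with an arithmetically ample $\bar D$. The following hold uniformly for finite morphisms $X\to P$ with $X$ irreducible of dimension $N$.
\begin{enumerate}
\item[(A)] For fixed $\bar F_i$ on $P$ we have $\bar F_0\cdots\bar F_N\cdot X=O(\bar D^{N+1}\cdot X)$. A fixed change of models and metrics changes this number by $O(D^N\cdot X)$.
\item[(B)] An ample $F$ has an arithmetically nef metrization $\bar F$. For any such metrization, the essential minimum $e(\bar F,X)$ satisfies
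$$\frac{\bar F^{N+1}\cdot X}{(N+1)F^N\cdot X}\le e(\bar F,X)\le\frac{\bar F^{N+1}\cdot X}{F^N\cdot X}.$$
\end{enumerate}
Here (A) holds because $a\bar D\pm\bar F_i$ is nef for large $a$, and the inequalities in (B) are Zhang's \cite[Theorem 5.2]{Zh}.

\subsection{Frames}

Let $\bar S$ be a smooth projective toroidal compactification of $S$ and $E$ its Hodge bundle. We give $E$ the integral structure defined by the universal semi-abelian scheme \cite{FC}, and fixed \emph{smooth} metrics. The bundle $E$ is nef on $\bar S$ \cite{Ka}. There are an integer $b>0$ and an effective divisor $\partial$, with support the boundary, such that $b\omega-\partial$ is ample.

Let $V_{\Qb}=V^+\oplus V^-$ be the weight decomposition for $\mu$, and let $\bM$ be the centralizer of $\mu$ in $\bH$. It acts faithfully on $V^+$ and contains the homotheties of $V^+$. For this reason Tate twists will play no role, and we suppress them.

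Let $Z'=(\Gamma\cap\bH(\R)^+)\backslash\bH(\R)^+x$, a finite cover of $Z$. Each $\bH$-invariant tensor $s$ of $V$ gives Hodge classes on the abelian varieties $A_z$, $z\in Z'$. They are absolutely Hodge \cite{De}, and their de Rham components $s_\dR$ are algebraic sections over $Z'$, defined over $\Qb$. A \emph{frame} of $E_z$ is the restriction to $V^+$ of an isomorphism $V\to H^1_\dR(A_z)$ which takes each $s$ to $s_\dR$ and $V^+$ to $E_z$. For $y\in\check Z$, a \emph{frame} of $\check E_y=V/y$ is a map $V^+\to V/y$ induced by an element of $\bH$ which takes $V^-$ to $y$. The frames form $\bM$-torsors over $Z'$ and over $\check Z$.

An isomorphism $\check E_y\to E_z$ is \emph{admissible} if it takes frames to frames. We shall produce such maps as follows.
\begin{enumerate}
\item[(C)] Let $\phi:V\to H^1_\dR(A_z)$ take each $s$ to $s_\dR$, over some extension field. If $\phi^{-1}(E_z)$ and $y$ are the weight spaces, of weights $1$ and $-1$, of a cocharacter of $\bH$, then $y\in\check Z$ and $V/y\simeq\phi^{-1}(E_z)\to E_z$ is admissible.
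\end{enumerate}
Indeed, all cocharacters of $\bH$ splitting a given filtration are conjugate, so this one is conjugate to $\mu$.

\subsection{The varieties $X$ and $Y$}

Choose a maximal torus $\bT\subset\bM$ and positive roots of $\bH$ for which $\mu$ is dominant. Let $\varpi_1,\dots,\varpi_r$ be the fundamental weights. Apart from excluding compact factors, (ii) and (iii) are used only in the next lemma.

\begin{Lem}\label{weights}
For each $j$, a positive multiple of $\varpi_j$ is the highest weight of an irreducible $\bM$-submodule of $(V^+)^{\otimes k_j}$, for some $k_j\ge1$.
\end{Lem}

\begin{proof}
The cocharacter $\mu$ is nontrivial on every simple factor and has only two weights on $V$. So every irreducible constituent of $V_\C$ is nontrivial on exactly one simple factor, and we may treat the factors separately.

For $\mathfrak{sp}_{2n}$, the space $V^+$ contains the standard representation $U$ of $\mathfrak{gl}_n$, and $\wedge^jU$ has highest weight $\varpi_j$.

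For $\mathfrak{su}(n,n)$, write $U\oplus U'$ for the weight decomposition of the standard representation. As $V$ is self-dual, $V^+$ contains $U$ and $U'^*$. Their $j$-th exterior powers have highest weights $\varpi_j$ and $\varpi_{2n-j}$, for $1\le j\le n$.

For $\mathfrak{so}(n,2)$, use the usual coordinates $e_0,\dots,e_l$, where $l=\lfloor n/2\rfloor$ and $e_0$ corresponds to $\mathfrak{so}_2$. Let $\Sigma$ be the spin representation of $\mathfrak{so}_n$, or the sum of its half-spin representations. By (iii), $V^+$ contains $\Sigma$ twisted by $e_0/2$, which gives the spin weights. Since $\Sigma\otimes\Sigma$ contains $\wedge^j\C^n$ for $0\le j<l$, we also get the weights $e_0+\dots+e_j$. All fundamental weights are among these.
\end{proof}

For a vector space or vector bundle $F$ of rank $g$, let $\Phi(F)$ parametrize a complete flag of quotients of $F$, together with a rank one quotient $L_j$ of $F^{\otimes k_j}$ for each $j$. Let $Q_1,\dots,Q_g$ be the graded pieces of the flag, so that $Q_1+\dots+Q_i$ is the determinant of the quotient of rank $i$. Let $\Lambda$ be the free abelian group on the symbols $Q_i$ and $L_j$, and put
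$$\omega=Q_1+\dots+Q_g,\qquad \Theta=\sum_i(Q_1+\dots+Q_i)+\sum_jL_j .$$
Each $\lambda\in\Lambda$ defines a metrized line bundle on $P:=\Phi(E)$ and, using $V_\Z$ and $m$, on $\check P:=\Phi(\check E)$. The class $\Theta$ is ample on $\check P$. On $P$ the classes $L_j$, $\omega$ and $\Theta$ are nef, and
$$D:=\Theta+b\omega-\partial$$
is ample. We fix an arithmetically ample $\bar D$.

By Lemma \ref{weights} there is a point $q\in\Phi(V^+)$, fixed by the negative Borel subgroup of $\bM$, at which $\bT$ acts on each $L_j$ by a positive multiple of $\varpi_j$. The stabilizer of $q$ in $\bM$ is solvable, so it equals this Borel subgroup. The action of $\bT$ on the fibres at $q$ defines a homomorphism
$$w:\Lambda\to X^*(\bT)$$
with finite cokernel. We make all these choices once for $\bH_0$ and transport them by the element $\gamma$ of Proposition \ref{dual}. So $P$, $\check P$, $\Lambda$ and $w$ do not depend on $Z$.

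The images of $q$ under all frames form subvarieties
$$Y\subset\Phi(\check E)|_{\check Z}\quad\text{and}\quad X^\circ\subset\Phi(E)|_{Z'}$$
of the same dimension $N$. Here $Y$ is the full flag variety of $\bH$. Let $X\to P$ be the normalization of $P$ in $X^\circ$.

If $w(\kappa)=0$, a basis vector of the fibre of $\kappa$ at $q$ is fixed by the stabilizer of $q$. It therefore gives nowhere vanishing sections of $\kappa$ on $Y$ and on $X^\circ$, both written $t_\kappa$. They correspond under admissible isomorphisms, and the one on $Y$ is $\bH$-invariant.

\begin{Thm}\label{local}
\begin{enumerate}
\item There is $\nu>0$, depending on $Z$, such that
$$\lambda_1\cdots\lambda_N\cdot X=\nu\;\lambda_1\cdots\lambda_N\cdot Y\quad\text{for all }\lambda_i\in\Lambda .$$
\item Put $R=2+\nu^{-1}\bar D^{N+1}\cdot X$, and define symmetric multilinear forms on $\Lambda$ by
$$I_X=\nu^{-1}\bar\lambda_0\cdots\bar\lambda_N\cdot X,\qquad I_Y=\bar\lambda_0\cdots\bar\lambda_N\cdot Y,\qquad\delta=I_X-I_Y .$$
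Then for fixed $\kappa\in\ker w$ and $\lambda_i\in\Lambda$,
$$\delta(\kappa,\lambda_1,\dots,\lambda_N)=O(\log R+\log\ell).$$
\end{enumerate}
\end{Thm}

Part (1) is a form of the Hirzebruch--Mumford proportionality theorem \cite{Mu}. It will come out of the proof of (2). Since $D-\Theta$ is nef and $\partial$ does not contain the image of $X$, we have $\Theta^N\cdot X\le D^N\cdot X\le(\Theta+b\omega)^N\cdot X$. So (1) implies
\begin{equation}\label{degnu}
D^N\cdot X\asymp\nu .
\end{equation}

\section{Proportionality of heights}\label{s:prop}

In this section we assume Theorem \ref{local}. Fix a norm on the finite-dimensional space of symmetric $(N+1)$-linear forms on $\Lambda$.

\begin{Lem}\label{harm}
For fixed $\lambda_2,\dots,\lambda_N$ we have $\sum_i\delta(Q_i,Q_i,\lambda_2,\dots,\lambda_N)=O(1)$.
\end{Lem}

\begin{proof}
Given a vector bundle $F$ on $P$, choose an extension to a projective model and smooth metrics, and put
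$$c(F)=\widehat{\operatorname{ch}}_2(\bar F)\cdot\bar\lambda_2\cdots\bar\lambda_N\cdot X ,$$
as in \cite[\S2.4]{GS}. Modulo $O(\nu)$ this does not depend on the choices. Indeed, a change of metric contributes the integral of a fixed Bott--Chern form, and a change of model is reduced to (A) by the splitting principle.

An exact sequence of vector bundles on $P$ extends to one on a suitable model. So $c$ is additive, again up to the integral of a fixed form. Hence $c$ modulo $O(\nu)$ factors through $K_0(P)\otimes\Q$.

By Esnault and Viehweg \cite{EV}, the Chern classes of the canonical extension of $H^1_\dR$ vanish in the rational Chow ring of $\bar S$. This bundle is an extension of $E^\vee$ by $E$. So in $K_0(P)\otimes\Q$,
$$\sum_i\big([Q_i]+[Q_i^{-1}]\big)=[E]+[E^\vee]=2g .$$
Applying $c$ gives $\sum_iI_X(Q_i,Q_i,\lambda_2,\dots,\lambda_N)=O(1)$. The same argument applies to $Y$, using the sequence $0\to\check E^\vee\to V\otimes\mathcal O\to\check E\to0$ and the boundedness of $m$.
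\end{proof}

\begin{Lem}\label{wall}
Fix an index $i$ and a class $\lambda=\sum_{j\ne i}a_jL_j$ with integers $a_j\ge0$. Then for every rational $\e\in(0,1)$,
$$\delta(\lambda,\dots,\lambda)=O(\e R)+O_\e(1).$$
\end{Lem}

\begin{proof}
On $Y$, the metrized bundle $\bar\lambda$ is pulled back from $\prod_{j\ne i}\mathbb P(V^{\otimes k_j})$. The image of $Y$ there is a partial flag variety of dimension $N-1$. So $\lambda^N\cdot Y=0$ and $I_Y(\lambda,\dots,\lambda)=0$. By Theorem \ref{local}(1), also $\lambda^N\cdot X=0$.

The class $F_\e=\lambda+\e D$ is ample on the fixed variety $P$. Give it a nef metrization, independent of $Z$. By (A) and \eqref{degnu},
\begin{equation}\label{pert}
\nu^{-1}\bar F_\e^{N+1}\cdot X=I_X(\lambda,\dots,\lambda)+O(\e R)+O_\e(1),
\end{equation}
and $F_\e^N\cdot X=O(\e\nu)$.

On $P(\Qb)$ we have $h_{\bar F_\e}\le Ch_{\bar D}+O_\e(1)$, with $C$ independent of $\e$. By (B), $e(\bar D,X)=O(R)$, and hence $e(\bar F_\e,X)\le O(R)+O_\e(1)$. Using (B) again,
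$$0\le\bar F_\e^{N+1}\cdot X\le(N+1)\,(F_\e^N\cdot X)\,e(\bar F_\e,X)\le\nu\big(O(\e R)+O_\e(1)\big).$$
The claim now follows from \eqref{pert}.
\end{proof}

\begin{Lem}\label{boot}
We have $R\ll\ell+\|\delta\|$.
\end{Lem}

\begin{proof}
Let $\lambda=\Theta+b\omega=D+\partial$. This class is nef, so we can form $\bar F_\e$ as above, and \eqref{pert} holds. The difference $F_\e-D=\partial+\e D$ is the sum of an ample class and an effective divisor not containing the image of $X$. Hence
$$(\bar F_\e^{N+1}-\bar D^{N+1})\cdot X=(\bar F_\e-\bar D)\sum_{a=0}^N\bar F_\e^a\bar D^{N-a}\cdot X\ge-O_\e(\nu).$$
For a small fixed $\e$, this and \eqref{pert} give $R\ll1+\|I_X\|$. Finally $Y=\gamma Y_0$ for a fixed $Y_0$, so $\|I_Y\|\ll\ell$ by Proposition \ref{dual} and (A).
\end{proof}

\begin{Lem}\label{alg}
Let $\beta$ be a real symmetric $(N+1)$-linear form on $\Lambda$. Suppose that $\beta(\kappa,\cdots)=0$ for $\kappa\in\ker w$, that $\sum_i\beta(Q_i,Q_i,\cdots)=0$, and that $\beta(\lambda,\dots,\lambda)=0$ for all $\lambda$ as in Lemma \ref{wall}. Then $\beta=0$.
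\end{Lem}

\begin{proof}
By the first condition, $\beta$ is the polarization of a homogeneous polynomial $f$ of degree $N+1$ on $X^*(\bT)\otimes\R$. The weights of $V$ are the $\pm w(Q_i)$, so $\sum_iw(Q_i)^{\otimes2}$ is positive definite and invariant under the Weyl group. The second condition says that $f$ is harmonic for the corresponding Euclidean structure. The third says that $f$ vanishes on the mirror of each simple reflection $\sigma$.

The harmonic polynomial $f+f\circ\sigma$ vanishes on the mirror together with its normal derivative, so it is zero. Thus $f$ is anti-invariant under the Weyl group, and hence divisible by the product of the $N$ positive coroots. The quotient is an invariant linear form. It is zero because $\bH$ is semisimple.
\end{proof}

\noindent{\bf Proof of Theorem \ref{main}:}
Finitely many of the linear conditions in Lemma \ref{alg} already force $\beta=0$, and the corresponding linear functionals then bound the norm. Theorem \ref{local}(2) and Lemmas \ref{harm} and \ref{wall} therefore give
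$$\|\delta\|\le O(\log R+\log\ell+\e R)+O_\e(1)\le O(\e R+\e\ell)+O_\e(1).$$
For small $\e$, Lemma \ref{boot} turns this into $\|\delta\|\le O(\e\ell)+O_\e(1)$.

Let $d=\dim Z$ and $a=(d+1)\,\omega^d\Theta^{N-d}\cdot Y$, a positive constant. The bundle $\bar\omega$ is pulled back from $\check Z$, respectively from the closure $\bar Z$ of $Z$ in $\bar S$. The projection formula and Theorem \ref{local}(1) give
$$h(\check Z)=a^{-1}I_Y(\omega^{d+1}\Theta^{N-d}),\qquad h(Z)=a^{-1}I_X(\omega^{d+1}\Theta^{N-d})+O(1).$$
The term $O(1)$ accounts for the two metrizations of $\omega$. It is bounded by (A), since $(b\omega-\partial)^d\cdot\bar Z\le(b\omega)^d\cdot\bar Z$. This proves the first assertion. The second follows from it, \eqref{hth} and Proposition \ref{dual}. \qed

\medskip
\noindent{\bf Proof of Corollary \ref{north}:}
By (B), applied on the minimal compactification, the essential minimum of $h_{\bar\omega}$ on $Z$ lies between $h(Z)-O(1)$ and $(d+1)h(Z)+O(1)$. By Faltings' comparison \cite[V.4]{FC}, $h_F=h_{\bar\omega}+O(\log(2+|h_{\bar\omega}|))$ on $S(\Qb)$. Now apply Theorem \ref{main}. \qed

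\medskip
\noindent{\bf Proof of Corollary \ref{NL}:}
Let $V$ be the Clifford algebra of $L_\Q$ with a Kuga--Satake symplectic form and any self-dual lattice. We get a finite morphism from a finite cover of the orthogonal Shimura variety to $S$, which extends to the minimal compactifications. It pulls $\omega$ back to the bundle of forms of some weight $k>0$. So $h_L(Z_W)=h(Z)/k+O(1)$, where $Z$ is the image of a component above $Z_W$.

The Hodge group of $Z$ is the image of $\operatorname{Spin}(W)$. As $V$ is free over the even Clifford algebra of $W_\Q$, all spin representations occur, and $Z$ is of standard type.

The compact dual $\check Z$ is the image of the quadric $\mathcal Q_W\subset\mathbb P(W)$ under a fixed morphism on $\mathcal Q_L$ which pulls $\det\check E$ back to $\mathcal O(k)$. Arguing as in Lemma \ref{nondiv} inside $\operatorname{Spin}(L)$, we may assume that the period domain of $W$ has a point $x$ in a fixed compact set. Then $h(\check Z)=k\,h(\mathcal Q_W)+O(1)$, where $\mathcal O(1)$ is metrized by $L$ and the Hodge metric at $x$.

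For this metric $W$ has covolume $|\det W|^{1/2}$, and the quadratic form is diagonal with entries $\pm1$ in an orthonormal basis. The form divided by $c(W)$ is primitive up to a factor $2$. The induction formula for the hypersurface $\mathcal Q_W\subset\mathbb P(W)$ gives
$$\overline{\mathcal O(1)}^{\,d+1}\cdot\mathcal Q_W=2\log|\det W|^{1/2}-\log c(W)+O(1).$$
Divide by $(d+1)\deg\mathcal Q_W=2d+2$, and apply Theorem \ref{main} and Proposition \ref{dual}. \qed

\section{Archimedean places and good primes}\label{s:good}

We call $p$ \emph{good} if $p\nmid c_0\disc(Z)$. By Lemma \ref{reductive}, the results of Kisin \cite[\S2.3]{Kis} and Madapusi Pera \cite[\S4.3]{MP} apply at such a prime (see \cite{Wu} for a summary). They say that the tensors $s_\dR$ extend over the integral toroidal compactification, where they define a torsor under the reductive model of the group. We use the following consequence.

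\begin{Thm}[Kisin, Madapusi Pera]\label{KMP}
Let $p$ be good and $z\in Z'(\Qb_p)$. There is an isomorphism $\phi:V\otimes\Qb_p\to H^1_\dR(A_z)$, taking each $s$ to $s_\dR$, such that $\phi(V_\Z\otimes\Zb_p)\cap E_z$ is the lattice defined by the semi-abelian model of $A_z$.
\end{Thm}

\begin{Prop}\label{isom}
Let $v$ be an archimedean place of $\Qb$ or a place above a good prime. In the first case give $E$ the Hodge metric. Then for $\kappa\in\ker w$ the functions $\|t_\kappa\|_v$ on $X^\circ$ and on $Y$ are constant and equal.
\end{Prop}

\begin{proof}
The isometries in $\bH$ act transitively on $Y$. They form a compact real form in the first case, and the $\Zb_p$-points of a reductive model in the second. So $\|t_\kappa\|_v$ is constant on $Y$. It now suffices to find, for each $z\in Z'(\Qb)$, an admissible isometry $\check E_y\to E_z$ for some $y$.

At a good prime take $\phi$ from Theorem \ref{KMP}. The stabilizer of $\phi^{-1}(E_z)$ extends to a parabolic subgroup of the reductive model over $\Zb_p$. So this filtration is split by an integral cocharacter, and the map in (C) is an isometry.

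Let $v:\Qb\to\C$. The classes $s$ are absolutely Hodge, so they give rational Hodge classes on the conjugate variety $A_z^v$. Choose $\phi:V_\C\to H^1(A_z^v,\C)$ matching them. Write $m(u,u')=\psi(u,\iota u')$, where $\iota$ is the Weil operator of $x$ composed with complex conjugation. Likewise the pullback of the Hodge metric of $A_z^v$ is $m'(u,u')=\psi(u,\iota'u')$.

The antilinear maps $\iota$ and $\iota'$ both fix every rational $\bH$-invariant tensor. Hence $\eta=\iota^{-1}\iota'$ lies in $\bH(\C)$. Since $m'(u,u')=m(u,\eta u')$, the element $\eta$ is positive and self-adjoint, and so $\eta^{1/2}\in\bH(\C)$. Replacing $\phi$ by $\phi\eta^{-1/2}$, we may assume that $\phi$ is an isometry. The Hodge decomposition is orthogonal, so (C) with $y=\phi^{-1}(H^{0,1})$ gives an admissible isometry.
\end{proof}

Metrize $\mathcal O(\partial)$ so that $\vartheta_v:=-\log\|1\|_v\ge0$ at all places. By Mumford \cite{Mu}, the Hodge metric and the smooth metric on $E$ agree up to a factor bounded by a fixed power of $2+\vartheta_v$. The same then holds for the induced metrics on $\kappa$. Hence for archimedean $v$ and the \emph{smooth} metric,
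\begin{equation}\label{loglog}
\log\|t_\kappa\|_v\big|_{X^\circ}=\log\|t_\kappa\|_v\big|_Y+O(\log(2+\vartheta_v)).
\end{equation}
In particular $t_\kappa$ and its inverse have logarithmic growth. Since $X$ is normal, $t_\kappa$ extends to a nowhere vanishing section on $X$.

\section{Hodge--Tate periods}\label{s:HT}

Fix any prime $p$ and an embedding $v:\Qb\to\C_p$. Models will be projective and flat over the ring of integers of a finite extension of the completed maximal unramified extension of $\Q_p$.

\begin{Prop}\label{padic}
Theorem \ref{local}(1) holds. For fixed $\kappa\in\ker w$ and $\lambda_i\in\Lambda$, and for $\varphi=-\log\|t_\kappa\|_v$,
$$\frac1\nu\int_{X_v}\varphi\;c_1(\bar\lambda_1)\cdots c_1(\bar\lambda_N)=\int_{Y_v}\varphi\;c_1(\bar\lambda_1)\cdots c_1(\bar\lambda_N)+O\Big(\frac{\log p}p\Big).$$
\end{Prop}

\subsection{Two tools}

The first is the finite level form of Scholze's period map \cite{Sch}, taken from Pilloni and Stroh \cite[\S1]{PS}. The bound on $E/E^\flat$ is due to Fargues.

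\begin{Thm}\label{PSthm}
Let $n\ge3$. The toroidal compactification of level $12p^n$ has a normal model carrying a locally free subsheaf $E^\flat\subset E$ and a surjection
$$V_\Z\otimes\mathcal O\to E^\flat/p^{n-2}E^\flat$$
with the following properties. At each point of the open part, and for each trivialization of $H^1_{\text{\rm\'et}}(A,\Z_p)$ compatible with the level structure, $E^\flat$ is the image of the Hodge--Tate map $V_\Z\otimes\mathcal O_{\C_p}\to E$, and the surjection is the reduction of this map. Moreover $E/E^\flat$ is killed there by $p^{1/(p-1)}$ if $p>2$, and by $4$ if $p=2$.
\end{Thm}

The second is a version of Zariski's lemma.

\begin{Lem}\label{zar}
Let $\cY_0$ be a model of $Y$ with an ample line bundle $\Theta$. There are a normal model $\cY\to\cY_0$, with special fibre $\sum m_FF$, and vertical Cartier divisors $D_1,\dots,D_s$ on $\cY$ with the following property. If real numbers $a_F$ satisfy
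$$\sum_Fa_F\,(D_j\cdot\Theta^{N-1}\cdot F)=0\quad\text{for all }j,$$
then $a_F/m_F$ is the same for all components $F$ which are not contracted in $\cY_0$.
\end{Lem}

\begin{proof}
We may assume $\cY_0$ normal. It has finitely many non-regular points of codimension two, all in the special fibre. By Lipman's resolution of two-dimensional schemes \cite{Li}, there is a normalized vertical blow-up $\cY$ which is regular above an open set $U\subset\cY_0$ whose complement is vertical of dimension at most $N-2$.

Let $F_1,\dots,F_s$ be the vertical components whose images have dimension at least $N-1$. Shrink $U$ so that no other component lies above it. After a further normalized blow-up, trivial above $U$, there are effective Cartier divisors $D_j$ equal to $F_j$ above $U$. All other components $F$ have zero degree against any class $D_j\cdot\Theta^{N-1}$.

The numbers $b_{ij}=D_j\cdot\Theta^{N-1}\cdot F_i=D_i\cdot D_j\cdot\Theta^{N-1}$ are symmetric, nonnegative for $i\ne j$, and satisfy $\sum_im_ib_{ij}=0$. So the hypothesis gives
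$$0=\sum_{i,j}b_{ij}a_ia_j=-\sum_{i<j}b_{ij}m_im_j\Big(\frac{a_i}{m_i}-\frac{a_j}{m_j}\Big)^2 .$$
It remains to see that the graph with edges $\{b_{ij}>0\}$ is connected. We have $b_{ij}>0$ whenever $i\neq j$ and the image of $F_i\cap F_j$ has dimension $N-1$, and the fibres of $\cY\to\cY_0$ are connected. If the graph were disconnected, the special fibre of $\cY_0$ could therefore be disconnected by removing a closed set of dimension at most $N-2$. Cutting with $N-1$ general hypersurfaces, we would get a model of a geometrically connected curve with disconnected special fibre. This is impossible.
\end{proof}

\subsection{Proof of Proposition \ref{padic}}

Let $\check{\mathcal P}$ be the scheme obtained by applying $\Phi$ to the universal bundle on the Grassmannian of all rank $g$ quotients of $V_\Z$. Let $\cY_0$ be the closure of $Y$ in it, and choose $\cY$ and $D_j$ by Lemma \ref{zar}. The model $\cY$ is the blow-up of $\cY_0$ in a vertical ideal. Each $D_j$ is a difference of two Cartier divisors cut out by vertical ideals of $\cY_0$. We regard these finitely many ideals as ideals $J$ on $\check{\mathcal P}$. Choose $n$ so large that all of them contain $p^{n-3}$. No bound on $n$ is needed.

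\smallskip
\emph{The period map on points.} Let $X_n\to X$ be the connected normal cover of level $12p^n$, of degree $e_n$, with open part $X_n^\circ$. Let $\xi\in X_n^\circ(\Qb)$ lie over $z\in Z'$. A lift to the period domain gives a trivialization of $H^1_{\text{\'et}}(A_z,\Z_p)$ compatible with the tensors and the level structure.

By the theorem of Blasius and Wintenberger \cite{Bl}, the $p$-adic comparison isomorphism takes each $s$ to $s_\dR$. So the Hodge--Tate decomposition is an isomorphism $V\otimes\C_p\to\operatorname{gr}H^1_\dR(A_z)\otimes\C_p$ preserving the tensors. By (C), the kernel $y$ of the Hodge--Tate map lies in $\check Z(\C_p)$, and $\check E_y\to E_z$ is admissible. It is an isometry for the lattice $E^\flat$. Transporting $\xi$ by this map, we get a point $\pi(\xi)\in Y(\C_p)$.

Write $\lambda^\flat$ for $\lambda\in\Lambda$ with the model defined by $E^\flat$, and put $\varphi^\flat=-\log\|t_\kappa\|^\flat$. Then
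\begin{equation}\label{phiflat}
\varphi^\flat(\xi)=\varphi(\pi(\xi)).
\end{equation}

\smallskip
\emph{The period map on special fibres.} Let $\cX_0$ be the normalization of $\Phi(E^\flat)$ in $X_n$. The surjection of Theorem \ref{PSthm} defines a morphism
$$f_0:\cX_0/p^{n-2}\to\check{\mathcal P}/p^{n-2}$$
with $f_0^*\lambda=\lambda^\flat$ and $f_0(\xi)\equiv\pi(\xi)$ modulo $p^{n-2}$. For each of our ideals $J$, let $J^\flat$ be the ideal of $\cX_0$ which contains $p^{n-2}$ and reduces to the pullback of $J$. Let $\cX$ be the normalized blow-up of $\cX_0$ in all the $J^\flat$.

Take local generators $u_0=p^{n-3},u_1,\dots,u_k$ of $J$, and lifts $u_i^\flat$ of $f_0^*u_i$. Then $u_i^\flat(\xi)\equiv u_i(\pi(\xi))$ modulo $p^{n-2}$. So the vectors $(u_i^\flat(\xi))_i$ and $(u_i(\pi(\xi)))_i$ have the same maximum norm and the same reduction in $\mathbb P^k$.

Every closed point of $\cX$ is the reduction of some $\xi\in X_n^\circ(\Qb)$. Hence $f_0$ and the functions $u_i^\flat$ define a morphism $f$ from the reduced special fibre of $\cX$ to that of $\cY$, which takes the reduction of $\xi$ to that of $\pi(\xi)$. For the same reason, the assignments $u_i\mapsto u_i^\flat$ glue to an isomorphism between $f^*(J\mathcal O_\cY)$ and the restriction of the line bundle $J^\flat\mathcal O_\cX$. Therefore $f^*\mathcal O(D_j)$ is the restriction of $\mathcal O(D_j^\flat)$, for a vertical Cartier divisor $D_j^\flat$ on $\cX$.

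\smallskip
\emph{The degree of the period map is constant.} Let $\sum m_GG$ be the special fibre of $\cX$, and write
$$e_n^{-1}f_*\Big(\sum m_GG\Big)=\sum a_FF .$$
The line bundle $\mathcal O(D_j^\flat)$ is trivial on the generic fibre, and intersection numbers are constant in flat families. By the projection formula,
$$\sum_Fa_F\,(D_j\cdot\Theta^{N-1}\cdot F)=e_n^{-1}\sum_Gm_G\,\big(D_j^\flat\cdot(\Theta^\flat)^{N-1}\cdot G\big)=0 .$$
By Lemma \ref{zar} there is $\nu$ with $a_F=\nu m_F$ for all $F$ not contracted in $\cY_0$. The contracted components have degree zero against $\lambda_1\cdots\lambda_N$. Computing degrees on the special fibres, we obtain
$$\lambda_1\cdots\lambda_N\cdot X=\nu\;\lambda_1\cdots\lambda_N\cdot Y .$$
Since $(\Theta+b\omega)^N\cdot X\ge D^N\cdot X>0$, the number $\nu$ is positive and independent of $v$. This proves Theorem \ref{local}(1), and hence \eqref{degnu}.

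If $G$ dominates $F$, then $\varphi^\flat(G)=\varphi(F)$ by \eqref{phiflat}. The other components $G$ have degree zero against $\lambda_1^\flat\cdots\lambda_N^\flat$. So \eqref{CLm} gives the exact identity
\begin{equation}\label{exact}
e_n^{-1}\int_{X_{n,v}}\varphi^\flat\;c_1(\lambda_1^\flat)\cdots c_1(\lambda_N^\flat)=\nu\int_{Y_v}\varphi\;c_1(\bar\lambda_1)\cdots c_1(\bar\lambda_N).
\end{equation}

\smallskip
\emph{Return to the original metrics.} On the left of \eqref{exact}, replace $\kappa^\flat,\lambda_1^\flat,\dots,\lambda_N^\flat$ by $\bar\kappa,\bar\lambda_1,\dots,\bar\lambda_N$, one at a time. By integration by parts, each step changes the integral by $\int u\,c_1(\cdot)\cdots c_1(\cdot)$. Here $u$ is the logarithm of the ratio of the two metrics being exchanged, and the Chern forms are those of the other $N$ bundles. By Theorem \ref{PSthm}, $u=O(\log p/p)$.

Each $\bar\lambda$ is a fixed difference of relatively ample bundles on a fixed model of $P$. Each $\lambda$ is also a fixed difference of classes in $\Lambda$ which are ample on $\check{\mathcal P}$, and for such a class $\lambda^\flat=f_0^*\lambda$ is nef on the special fibre. So each of the measures above is a bounded combination of positive measures, whose masses are degrees of fixed line bundles on $X_n$. By \eqref{degnu} its total variation is $O(e_n\nu)$. The proposition follows. \qed

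\subsection{Proof of Theorem \ref{local}}

Only (2) remains. Apply \eqref{sumv} with the sections $t_\kappa$ on $X$ and on $Y$. This writes $\delta(\kappa,\lambda_1,\dots,\lambda_N)$ as a sum over places. By (1), the two measures at each place have the same total mass, after the one on $X$ is divided by $\nu$.

The good primes contribute zero, by Proposition \ref{isom}. By Proposition \ref{padic}, the other primes contribute
$$O\Big(\sum_{p\mid c_0\disc(Z)}\frac{\log p}p\Big)=O(\log\ell).$$

At an archimedean place, the measure $c_1(\bar\lambda_1)\cdots c_1(\bar\lambda_N)$ on $X_v$ is bounded in absolute value by a fixed multiple of $c_1(\bar D)^N$. By \eqref{loglog}, these places contribute
$$O\Big(\frac1\nu\sum_{v\mid\infty}n_v\int_{X_v}\log(2+\vartheta_v)\,c_1(\bar D)^N\Big).$$
Effective cycles have nonnegative height for $\bar D$. So the induction formula and (A) give
$$\sum_{v\mid\infty}n_v\int_{X_v}\vartheta_v\,c_1(\bar D)^N\le\overline{\mathcal O(\partial)}\cdot\bar D^N\cdot X=O(\nu R).$$
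By Jensen's inequality and \eqref{degnu}, the archimedean contribution is $O(\log R)$. \qed

\begin{thebibliography}{EMV}

\bibitem[Au]{Au} P. Autissier, \emph{Hauteur des correspondances de Hecke}, Bull. Soc. Math. France 131 (2003).

\bibitem[Bl]{Bl} D. Blasius, \emph{A $p$-adic property of Hodge classes on abelian varieties}, in: Motives, Proc. Sympos. Pure Math. 55, Part 2, 1994.

\bibitem[BGS]{BGS} J.-B. Bost, H. Gillet and C. Soul\'e, \emph{Heights of projective varieties and positive Green forms}, J. Amer. Math. Soc. 7 (1994).

\bibitem[BBK]{BBK} J. H. Bruinier, J. I. Burgos Gil and U. K\"uhn, \emph{Borcherds products and arithmetic intersection theory on Hilbert modular surfaces}, Duke Math. J. 139 (2007).

\bibitem[BH]{BH} J. H. Bruinier and B. Howard, \emph{Arithmetic volumes of unitary Shimura varieties}, arXiv:2105.11274.

\bibitem[CL]{CL} A. Chambert-Loir, \emph{Mesures et \'equidistribution sur les espaces de Berkovich}, J. reine angew. Math. 595 (2006).

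\bibitem[CU]{CU} L. Clozel and E. Ullmo, \emph{\'Equidistribution de sous-vari\'et\'es sp\'eciales}, Ann. of Math. 161 (2005).

\bibitem[Co]{Co} P. Cohen, \emph{On the coefficients of the transformation polynomials for the elliptic modular function}, Math. Proc. Cambridge Philos. Soc. 95 (1984).

\bibitem[DM]{DM} S. G. Dani and G. A. Margulis, \emph{Asymptotic behaviour of trajectories of unipotent flows on homogeneous spaces}, Proc. Indian Acad. Sci. Math. Sci. 101 (1991).

\bibitem[De]{De} P. Deligne, \emph{Hodge cycles on abelian varieties}, Lecture Notes in Math. 900, Springer, 1982.

\bibitem[EMV]{EMV} M. Einsiedler, G. Margulis and A. Venkatesh, \emph{Effective equidistribution for closed orbits of semisimple groups on homogeneous spaces}, Invent. Math. 177 (2009).

\bibitem[EV]{EV} H. Esnault and E. Viehweg, \emph{Chern classes of Gauss--Manin bundles of weight 1 vanish}, K-Theory 26 (2002).

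\bibitem[FC]{FC} G. Faltings and C.-L. Chai, \emph{Degeneration of abelian varieties}, Springer, 1990.

\bibitem[GS]{GS} H. Gillet and C. Soul\'e, \emph{An arithmetic Riemann--Roch theorem}, Invent. Math. 110 (1992).

\bibitem[GO]{GO} A. Gorodnik and H. Oh, \emph{Rational points on homogeneous varieties and equidistribution of adelic periods}, with an appendix by M. Borovoi, Geom. Funct. Anal. 21 (2011).

\bibitem[Gu]{Gu} Z. Guo, \emph{Modular heights of unitary Shimura varieties III: proof of the main theorem}, arXiv:2606.19158.

\bibitem[GZ]{GZ} Z. Guo and R. Zhao, \emph{Adelic line bundles and heights of CM tori}, arXiv:2612.14335.

\bibitem[H\"o]{Ho} F. H\"ormann, \emph{The geometric and arithmetic volume of Shimura varieties of orthogonal type}, arXiv:1105.5357.

\bibitem[Ka]{Ka} Y. Kawamata, \emph{Characterization of abelian varieties}, Compositio Math. 43 (1981).

\bibitem[Kie]{Kie} J. Kieffer, \emph{Degree and height estimates for modular equations on PEL Shimura varieties}, J. London Math. Soc. 105 (2022).

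\bibitem[Kis]{Kis} M. Kisin, \emph{Integral models for Shimura varieties of abelian type}, J. Amer. Math. Soc. 23 (2010).

\bibitem[K\"o]{Ko} K. K\"ohler, \emph{A Hirzebruch proportionality principle in Arakelov geometry}, in: Number fields and function fields---two parallel worlds, Birkh\"auser, 2005.

\bibitem[KRY]{KRY} S. Kudla, M. Rapoport and T. Yang, \emph{Modular forms and special cycles on Shimura curves}, Princeton Univ. Press, 2006.

\bibitem[Li]{Li} J. Lipman, \emph{Desingularization of two-dimensional schemes}, Ann. of Math. 107 (1978).

\bibitem[LL]{LL} \emph{On the likelihood of likely intersections}, preprint, arXiv:2612.07478.

\bibitem[MP]{MP} K. Madapusi Pera, \emph{Toroidal compactifications of integral models of Shimura varieties of Hodge type}, Ann. Sci. \'Ec. Norm. Sup\'er. 52 (2019).

\bibitem[MR]{MR} V. Maillot and D. R\"ossler, \emph{Conjectures sur les d\'eriv\'ees logarithmiques des fonctions $L$ d'Artin aux entiers n\'egatifs}, Math. Res. Lett. 9 (2002).

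\bibitem[Mu]{Mu} D. Mumford, \emph{Hirzebruch's proportionality theorem in the non-compact case}, Invent. Math. 42 (1977).

\bibitem[PST]{PST} J. Pila, A. Shankar and J. Tsimerman, \emph{Canonical heights on Shimura varieties and the Andr\'e--Oort conjecture}, with an appendix by H. Esnault and M. Groechenig, arXiv:2109.08788.

\bibitem[PS]{PS} V. Pilloni and B. Stroh, \emph{Cohomologie coh\'erente et repr\'esentations galoisiennes}, Ann. Math. Qu\'ebec 40 (2016).

\bibitem[Sa]{Sa} I. Satake, \emph{Holomorphic imbeddings of symmetric domains into a Siegel space}, Amer. J. Math. 87 (1965).

\bibitem[Sch]{Sch} P. Scholze, \emph{On torsion in the cohomology of locally symmetric varieties}, Ann. of Math. 182 (2015).

\bibitem[Wu]{Wu} P. Wu, \emph{Principal bundles on toroidal compactifications of integral canonical models of abelian-type Shimura varieties}, arXiv:2601.07720.

\bibitem[Yu]{Yu} X. Yuan, \emph{Modular heights of quaternionic Shimura curves}, preprint, 2022.

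\bibitem[Zh]{Zh} S. Zhang, \emph{Positive line bundles on arithmetic varieties}, J. Amer. Math. Soc. 8 (1995).

\end{thebibliography}

\end{document}
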